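\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,times,natbib,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\ri}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Convex De-Biased Estimation of ARMA Spectra\\ with Arbitrary Dynamic Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Whittle likelihood and its de-biased form are fast tools for fitting spectral models. Their guarantees, however, are asymptotic, deteriorate with the dynamic range of the spectrum, and concern the global maximum of a non-concave function. We propose an estimator of autoregressive moving average (ARMA) spectra that has none of these drawbacks. It is any solution of a semidefinite feasibility problem that matches prewhitened, tapered periodograms to their exact expectations. We prove that for every Gaussian ARMA model of order $k$, with high probability, the relative error of the fitted spectrum exceeds $\gamma$ on at most a fraction $\cO\{k\log n/(n\gamma^2)\}$ of frequencies, for all $\gamma\le1$. The constant is absolute and there is no condition on the roots, which may cancel, cluster, lie on the unit circle or be explosive. A matching lower bound holds already for spectra between 1 and 2, so dynamic range has no effect on the minimax rate. The estimator can be computed in time that is quasi-linear in $n$ and polynomial in $k$. We also cover unknown order, vector state-space models and approximately rational spectra such as the Mat\'ern, and we obtain forecasts with nearly parametric excess risk without assuming invertibility.
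\end{abstract}

\section{Introduction}
This paper presents an estimator of the spectrum of an ARMA process that is found by convex optimization, and whose accuracy does not depend on the dynamic range of the spectrum. Such models are usually fitted in one of three ways. Maximum likelihood is asymptotically efficient at a fixed model that is stationary, invertible and identified \citep{hannan1973}. The likelihood is not concave, however, and the usual theory fails when a root approaches the unit circle \citep{davis1996} or when two roots nearly cancel \citep{andrews2012}. Regression methods \citep{hannan1982} avoid a non-concave search, but they start from a long autoregression, whose order must grow as the moving average roots approach the circle. The third way is the frequency-domain approximation of \cite{whittle1953}. It is cheap to evaluate, but suffers from the leakage of power out of spectral peaks into troughs.

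Leakage is traditionally reduced by tapering and differencing \citep{dahlhaus1988,velasco2000}. \cite{sykulski2016} instead compare the periodogram with its exact expectation, which makes the score unbiased at every sample size. Their bound on the variance of the score is still proportional to $f_{\max}^2/f_{\min}^4$, where $f_{\min}$ and $f_{\max}$ bound the spectral density, and the user must still choose a taper and an order of differencing. This leaves a basic question open. Is a high dynamic range an obstacle to estimation, or only to particular estimators?

We show that for ARMA spectra it is no obstacle, statistically or computationally. We keep the principle of comparing periodograms with their exact expectations, apply it to all tapers at once, and treat the prewhitening filter as an unknown. After a semidefinite lifting of that filter, the comparisons become convex constraints. Their solution set is a finite-sample confidence region, and \emph{every} point in it is a fitted model with minimax-optimal relative error (Theorems~\ref{T:main} and~\ref{T:lower}). We know of no earlier polynomial-time estimator whose squared relative error is of order $(k\log n)^{\cO(1)}/n$ uniformly over ARMA models of order $k$.

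The closest finite-sample results come from system identification. The bounds of \cite{tsiamis2019,tsiamis2023} depend on the stability margin of the Kalman filter, that is, on the distance of the moving average roots from the circle. \cite{rashidinejad2020} remove this dependence for forecasting when those roots are real. For systems driven by \emph{observed} inputs, \cite{bakshi2023} recover the parameters under quantitative observability and controllability conditions. In the same setting, \cite{lee2022} estimates the impulse response, in absolute error, at a nearly optimal rate that is free of the memory length. We observe only the output, measure error relative to the spectrum, and need no such conditions.

Several of our ingredients have precedents. Semidefinite programming was applied to moving average models by \cite{stoica2000}, and multiscale constraints on the periodogram were used by \cite{davies2004}. \cite{lee2022} also works with lag matrices of geometrically increasing sizes. Filters learned by convex optimization are used to remove persistent components by \cite{harchaoui2015}, \cite{simchowitz2019} and \cite{bakshi2023}. The new steps here are the lifted constraints, the cross-multiplication argument of Lemma~\ref{L:cross}, and its conversion to a pointwise bound in Lemmas~\ref{L:point} and~\ref{L:most}.

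\section{Definitions and Notation}
We observe $X_1,\ldots,X_n\in\R^r$; the scalar case is $r=1$. Let $L$ be the lag operator. A polynomial $u(z)$ acts on a series as the filter $u(L)$, and is regarded as a function of frequency through $z=e^{-\ri\omega}$. We write
\[
\av{F}=\frac1{2\pi}\int_{-\pi}^{\pi}F(\omega)\,d\omega ,
\]
and $\meas$ denotes Lebesgue measure on $[-\pi,\pi]$ divided by $2\pi$. The letters $v$ and $w$ denote polynomials whose coefficients are complex row vectors of length $r$. For these, and for scalar polynomials, $\|v\|^2=\av{|v|^2}$ is the sum of the squared moduli of the coefficients. For matrices, $\|\cdot\|$ is the operator norm, $*$ is the conjugate transpose and $\preceq$ is the positive semidefinite order. The letters $C$ and $c$ denote positive absolute constants that may change from line to line.

Spectral densities are normalized so that unit white noise has density $I$. Our model of order $k$ is
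\begin{equation}\label{e:model}
a(L)X_t=b(L)\xi_t,\qquad k<t\le n,
\end{equation}
where $a$ is a real scalar polynomial, $b$ is a real $r\times r$ matrix polynomial, both have degree at most $k$, and $\xi$ is stationary with spectral density $g$. We set
\[
f=\frac{b\,g\,b^*}{|a|^2},\qquad f_0=\frac{b\,b^*}{|a|^2}.
\]
For an ARMA process $g=I$ and $f=f_0$. We allow $g$ to differ slightly from $I$ in order to include spectra that are only approximately rational. If $X$ is stationary then $f$ is its spectral density, and otherwise $f$ is the usual pseudo-spectrum. The initial values in~\eqref{e:model} are arbitrary.

The error of an estimate $\hat f$ is measured by
\[
\rho(\omega)=\bigl\|f(\omega)^{-1/2}\hat f(\omega)f(\omega)^{-1/2}-I\bigr\|,
\]
which equals $|\hat f(\omega)/f(\omega)-1|$ when $r=1$. Troughs therefore count as much as peaks.

\section{The Whittle Likelihood and Dynamic Range}
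For a scalar series with periodogram $I_n$, the Whittle likelihood is
\[
-\sum_{\omega}\left\{\log f(\omega;\theta)+\frac{I_n(\omega)}{f(\omega;\theta)}\right\},
\]
where the sum runs over the Fourier frequencies. The de-biased version of \cite{sykulski2016} replaces $f(\omega;\theta)$ with $E_\theta\{I_n(\omega)\}$, and likewise for a tapered periodogram. It rests on the identity
\begin{equation}\label{e:debias}
E\{|v(L)X_t|^2\}=\av{vfv^*},
\end{equation}
which holds for every stationary series and every filter $v$. If $v(z)=\sum_jh_je^{\ri\omega j}z^j$, then $|v(L)X_t|^2$ is a periodogram ordinate with taper $h$, and the right side is its expectation with leakage included.

Two difficulties remain after de-biasing. First, leaked power still contributes noise, and this noise can swamp a trough. Second, the right side of~\eqref{e:debias} is a nonlinear function of the coefficients of $a$ and $b$. Both difficulties disappear if~\eqref{e:debias} is applied to $a(L)X_t$. That series is a short moving average, and its expected periodograms are linear in $bb^*$. The problem is that $a$ is unknown.

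\section{A convex estimator}
\subsection{De-biased constraints for all tapers}
Set
\[
\Lambda=r+\log n,\qquad \eps_m=C_0\,(m\Lambda/n)^{1/2},
\]
where $C_0\ge4$ is an absolute constant fixed in the Appendix. Let $M$ be the largest power of two with $\eps_M\le1/2$; we assume $n$ is large enough for $M$ to exist. Then $n/(8C_0^2\Lambda)\le M\le n/(64\Lambda)$. Put $N=n-2M$ and, for a series $Z$, define
\[
\|v\|_Z^2=\frac1N\sum_{t=2M+1}^n|v(L)Z_t|^2 .
\]
This is an average of tapered periodograms over overlapping segments. We shall see that, simultaneously for all $v$ of degree at most $m$, where $k\le m\le M$,
\begin{equation}\label{e:raw}
\bigl|\,\|av\|_X^2-\av{v\,bb^*v^*}\,\bigr|\le\eps_m\av{v\,bb^*v^*}.
\end{equation}
Short filters thus give precise comparisons at low resolution, and long filters give rough comparisons at high resolution.

\subsection{Lifting the prewhitening filter}
Both sides of~\eqref{e:raw} depend on $a$ and $b$ only through products of pairs of coefficients. We take these products as the unknowns. Let $P=(P_{jl})_{j,l=0}^k$ be a real positive semidefinite matrix. Let $\Gamma=(\Gamma_{jl})_{j,l=0}^k$ be a real positive semidefinite matrix with $r\times r$ blocks. Write $P=\sum_ic_ic_i^T$, identify each vector $c_i$ with a polynomial, and define
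\[
A_P=\sum_i|c_i|^2,\qquad B_\Gamma(\omega)=\sum_{j,l}\Gamma_{jl}e^{-\ri\omega(j-l)},\qquad Q_P(v)=\sum_i\|c_iv\|_X^2 .
\]
The quantities $A_P$ and $Q_P(v)$ are linear in $P$, and do not depend on the choice of the $c_i$.

Let $\cC_k$ be the set of such pairs $(P,\Gamma)$ with $\tr P=1$ for which
\begin{equation}\label{e:constraint}
\bigl|Q_P(v)-\av{vB_\Gamma v^*}\bigr|\le\eps_m\av{vB_\Gamma v^*}\qquad\text{whenever }\deg v\le m,
\end{equation}
for every power of two $m$ with $k\le m\le M$. Each value of $m$ contributes two linear matrix inequalities, so $\cC_k$ is convex. Our estimator is
\begin{equation}\label{e:est}
\hat f=B_\Gamma/A_P\qquad\text{for any }(P,\Gamma)\in\cC_k .
\end{equation}
The matrix $P$ need not have rank one. By the Fej\'er--Riesz theorem, $\hat f$ is nevertheless an ARMA (pseudo-)spectrum of order at most $k$. If the order is unknown, we use the smallest $k\ge1$ for which $\cC_k$ is non-empty.

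\section{Examples}\label{S:examples}
\subsection{State-space models}
Let $X_t=Gs_t+e_t$ and $s_{t+1}=Fs_t+e_t'$, where $s_t\in\R^k$ and the pairs $(e_t,e_t')$ are independent and identically distributed centred Gaussian vectors. Take $a(z)=\det(I-zF)$. By the Cayley--Hamilton theorem, $a(L)X_t$ is a moving average of order $k$. If it has full rank, its Wold representation gives~\eqref{e:model} with $g=I$. No stability, observability or controllability is needed.

\subsection{Approximately rational spectra}
Suppose that $X$ is stationary and Gaussian, and that $(1-\eta)f_0\preceq f\preceq(1+\eta)f_0$ for some $f_0=bb^*/|a|^2$ of order $k$ with $\det b\not\equiv0$. Applying the transfer function $ab^{-1}$ to $X$ gives a process $\xi$ that satisfies~\eqref{e:model}, with $\|g-I\|\le\eta$. Our theory will require $\eta\le(k\Lambda/n)^{1/2}$.

The main example of \cite{sykulski2016} is the sampled Mat\'ern process. Its continuous-time spectrum is proportional to $x^{-\alpha}$, where $x=\omega^2+\kappa^2$ and $\alpha>1/2$. Sampling a rational continuous-time spectrum whose denominator has degree $2k$ gives an ARMA process of order $k$. For integer $\alpha$ the model therefore holds exactly with $k=\alpha$, for every $\kappa>0$.

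For other $\alpha$, we can take $k=\cO(\log^2n)$ and $\eta=\cO(1/n)$, uniformly over $n^{-D}\le\kappa\le1$, with constants depending on $\alpha$ and $D$. To see this, let $\beta$ be the fractional part of $\alpha$. Following \cite{bonito2015}, apply the trapezoidal rule with step $1/\log n$ to
\[
x^{-\beta}=\frac{\sin\pi\beta}{\pi}\int_{-\infty}^\infty\frac{e^{(1-\beta)y}}{e^y+x}\,dy .
\]
The integrand is analytic for $|\operatorname{Im}y|\le\pi/2$, and its modulus there is at most $\sqrt2$ times its value at $\operatorname{Re}y$. The relative error of the rule is therefore $\cO(n^{-\pi^2})$, uniformly in $x>0$. Now keep only the nodes with $|y|\le K\log n$, for a large constant $K$. The resulting rational function has $\cO(\log^2n)$ poles and never exceeds $(1+1/n)x^{-\beta}$. It is at least $(1-1/n)x^{-\beta}$ for $n^{-2D}\le x\le n^{1/(\alpha-1/2)}$. Larger values of $x$ contribute a fraction $\cO(1/n)$ of the aliased spectrum. Multiplying by $x^{\beta-\alpha}$ and summing over aliases proves the claim.

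\section{Properties of the Estimator}
In this section we state the error bound, its optimality, and its consequences for forecasting. The proofs are given in the Appendix. The only random event involved concerns $\xi$ alone, which is why no property of the roots enters the bound.

\begin{theorem}\label{T:main}
Assume that $X_1,\ldots,X_n$ satisfy~\eqref{e:model} with $1\le k\le M$, and that:
\begin{enumerate}
\item The polynomials are normalized so that $\|a\|=1$, and $\det b$ is not identically zero.
\item The process $\xi$ is centred, stationary and Gaussian, with $\|g(\omega)-I\|\le(k\Lambda/n)^{1/2}$ for almost every $\omega$.
\end{enumerate}
Then the following hold on an event $\cE$ of probability at least $1-n^{-2}$.
\begin{itemize}
\item[(a)] The set $\cC_k$ contains a pair with $B_\Gamma/A_P=f_0$.
\item[(b)] For every $k'\le k$ and every pair in $\cC_{k'}$, the estimate~\eqref{e:est} satisfies
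\begin{equation}\label{e:weak}
\meas\{\omega:\rho(\omega)>\gamma\}\le C\,\frac{rk(r+\log n)}{n\gamma^2}\qquad\text{for all }0<\gamma\le1,
\end{equation}
and consequently
\begin{equation}\label{e:strong}
\av{\min(1,\rho^2)}\le C\,\frac{rk(r+\log n)\log n}{n}.
\end{equation}
\item[(c)] Given $k$, a randomized algorithm finds a pair in $\cC_k$, with failure probability at most $n^{-2}$, in $n\,(rk\chi\log n)^{\cO(1)}$ real arithmetic operations. Here
\[
\chi=\log\Bigl(2+\mu^{-1}\sum_t|X_t|^2\Bigr),\qquad \mu=\min\{\av{v\,bb^*v^*}:\deg v\le M,\ \|v\|=1\}.
\]
\end{itemize}
\end{theorem}

Part (a) says that $\cC_k$ is a confidence region at every sample size, including at unit roots and cancelling roots. Together with (b), it shows that the estimator of smallest feasible order satisfies~\eqref{e:weak} for the smallest $k$ at which the assumptions hold. For the Mat\'ern spectra of Section~\ref{S:examples}, the right side of~\eqref{e:strong} is then $\cO(n^{-1}\log^4n)$, although the estimator makes no use of the Mat\'ern form.

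The dynamic range appears only in the running time, and there only through a logarithm. When $r=1$ we have $\mu\ge n^{-2k}\exp\av{\log|b|^2}$. This follows by factorizing $|b|^2$ and using $\|(1-\beta z)v\|\ge\|v\|/(1+\deg v)$ for $|\beta|\le1$. Thus $\chi$ is at most of order $k\log n$ plus the logarithm of a signal-to-noise ratio.

The next result shows that~\eqref{e:weak} cannot be improved for scalar series.

\begin{theorem}\label{T:lower}
Let $r=1$, $k\ge2$, $0<\gamma\le1/24$ and $n\gamma^2\ge Ck$. For every estimator there is a stationary, invertible Gaussian ARMA model of order $k$, with $1\le f\le2$, under which
\[
\meas\{\omega:\rho(\omega)>\gamma\}\ge c\,\frac{k\log(n\gamma^2/k)}{n\gamma^2}
\]
with probability at least $1/2$.
\end{theorem}

The two theorems match, up to a constant depending on $\nu$, whenever $k/\gamma^2\le n^{1-\nu}$ for a fixed $\nu>0$. In this range, the class of all ARMA spectra of order $k$ is no harder to estimate than the subclass whose dynamic range is at most two. Taking $\gamma=1/24$ shows that~\eqref{e:strong} is then within one factor of $\log n$ of the best possible.

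Theorem~\ref{T:main} allows large errors on a small set of frequencies. For forecasting these errors must be controlled too. The relevant loss is the one associated with the Whittle likelihood,
\[
D(f,\tilde f)=\av{f/\tilde f-1-\log(f/\tilde f)} .
\]

\begin{theorem}\label{T:forecast}
There is an absolute constant $C_2$ for which the following holds. In Theorem~\ref{T:main}, let $r=1$, $g=1$, $n\ge3$ and $k^3\log^3n\le n/C_2$, and put $\delta=C_2k\log^2n/n$. For a pair in $\cC_k$, write
\[
B_\Gamma=\hat\sigma^2\prod_{j=1}^k|1-\beta_jz|^2,\qquad|\beta_j|\le1,
\]
and let $\tilde f$ be obtained from $\hat f$ by replacing each $\beta_j$ with $(1-\delta)\beta_j$. On the event $\cE$:
\begin{itemize}
\item[(a)] $\av{\log^2(\hat f/f)}\le Ck^3\log^3n/n$.
\item[(b)] If $X$ is stationary and every zero of $a$ has modulus at least $1/(1-\delta)$, then
\[
D(f,\tilde f)\le Ck^3\log^3n/n .
\]
The one-step predictor of the model $\tilde f$, applied to the past of an independent copy of $X$, has mean squared error at most $\exp\{D(f,\tilde f)\}$ times the optimal one.
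\end{itemize}
\end{theorem}

The moving average roots are unrestricted in both parts. For comparison, when $X_t=\xi_t-\xi_{t-1}$ the best autoregression of order $m$ has excess error $1/(m+1)$. Balancing this against the usual estimation error $m/n$ gives only the rate $n^{-1/2}$. Part (b) allows complex moving average roots, which \cite{rashidinejad2020} do not. It excludes autoregressive roots within about $\delta$ of the circle, which they allow.

These results have limits. They concern rates, and we do not claim the asymptotic variance of maximum likelihood at a regular model. We have not shown that the dependence on $r$ in Theorem~\ref{T:main}, or on $k$ in Theorem~\ref{T:forecast}, is sharp. Spectra with an exact fractional power-law singularity do not satisfy Assumption 2. Finally, the constants have not been optimized, and we report no numerical experiments.

\section*{Appendix}
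We prove Theorem~\ref{T:main} through four lemmas. Lemma~\ref{L:noise} controls the sample moments of $\xi$, and is the only probabilistic step. Lemma~\ref{L:cross} shows that any feasible pair makes two trigonometric polynomials close as Toeplitz forms. Lemmas~\ref{L:point} and~\ref{L:most} turn closeness of forms into closeness at most frequencies. We then prove the three theorems in order.

We start with a concentration bound. Estimates of this kind for lagged white noise are standard in system identification; see, for example, \cite{oymak2019}.

\begin{lemma}\label{L:noise}
There is an absolute constant $C_1$ with the following property. Let $\xi$ be centred, stationary and Gaussian with $g\preceq2I$, and assume $1\le m_0\le n/(2\Lambda)$. Let $S$ be a set of $N$ consecutive integers, where $n/2\le N\le n$. With probability at least $1-n^{-2}$, for all $1\le m\le m_0$ and all $w$ of degree at most $m$,
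\[
\Bigl|\frac1N\sum_{t\in S}|w(L)\xi_t|^2-\av{wgw^*}\Bigr|\le C_1(m\Lambda/n)^{1/2}\|w\|^2 .
\]
\end{lemma}

\begin{proof}
For a finite interval $T$, let $J_T(\omega)=\sum_{t\in T}\xi_te^{-\ri\omega t}$. By Parseval's identity,
\begin{equation}\label{e:parseval}
\sum_{t\in\mathbb Z}|w(L)(\xi1_T)_t|^2=\av{|wJ_T|^2}\le\sup_\omega|J_T(\omega)|^2\,\|w\|^2 .
\end{equation}
Put $\mathcal I=J_SJ_S^*/N$. For $T=S$ the sum in~\eqref{e:parseval} equals $N\av{w\mathcal Iw^*}$. It has the same terms as $\sum_{t\in S}|w(L)\xi_t|^2$, apart from three groups of $m$ terms. These are the first $m$ terms of each sum and the $m$ terms that follow $S$. Each group is bounded by the right side of~\eqref{e:parseval} for one of three intervals $T$ of length at most $2m$, and each term has expectation at most $2\|w\|^2$.

Let $\Delta_m$ be the Fourier series of $\mathcal I-E\mathcal I$, truncated to lags $|\tau|\le m$. Since $w^*w$ has degree at most $m$, we have $\av{w(\mathcal I-E\mathcal I)w^*}=\av{w\Delta_mw^*}$. The quantity in the lemma is therefore at most
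\begin{equation}\label{e:three}
\Bigl\{\sup_\omega\|\Delta_m(\omega)\|+\frac3N\max_T\sup_\omega|J_T(\omega)|^2+\frac{6m}N\Bigr\}\|w\|^2 .
\end{equation}

We use the Hanson--Wright inequality \citep{rudelson2013}. For a centred real Gaussian vector $Y$ whose covariance has norm at most 2, a Hermitian matrix $G$ and $y>0$, it gives
\[
|Y^TGY-E(Y^TGY)|\le C(\|G\|_Fy^{1/2}+\|G\|y)
\]
with probability at least $1-2e^{-y}$, where $\|\cdot\|_F$ is the Frobenius norm.

Fix $\omega$ and a unit row vector $x\in\mathbb C^r$. Then $x\Delta_m(\omega)x^*$ is a centred quadratic form in $(\xi_t)_{t\in S}$. Its matrix is the Kronecker product of a rank-one projection and a matrix with at most $2m+1$ entries of modulus $1/N$ in each row. Hence both $\|G\|$ and $\|G\|_F^2$ are at most $(2m+1)/N$. Similarly, $|xJ_T(\omega)|^2$ is a rank-one form with $\|G\|\le2m$ and mean at most $4m$.

Take $y=C\Lambda$. We apply a union bound over $m$, the three intervals, $8n$ equally spaced frequencies, and a $1/4$-net of the unit sphere of size at most $9^{2r}$. Passing from the net to the sphere costs a factor of at most 2. Passing from the grid to all frequencies costs another constant factor, by Bernstein's inequality for trigonometric polynomials. With probability at least $1-n^{-2}$, and since $m\Lambda\le n$, we obtain
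\[
\sup_\omega\|\Delta_m\|\le C(m\Lambda/n)^{1/2},\qquad\sup_\omega|J_T|^2\le Cm\Lambda .
\]
Substitution in~\eqref{e:three} completes the proof.
\end{proof}

We now fix $C_0=4(1+\sqrt2\,C_1)$. Let $\cE$ be the event of Lemma~\ref{L:noise} with $m_0=2M$ and $S=\{2M+1,\ldots,n\}$. By Assumption 2, on $\cE$ we have
\begin{equation}\label{e:event}
\bigl|\,\|w\|_\xi^2-\|w\|^2\bigr|\le\tfrac14\eps_m\|w\|^2\qquad\text{whenever }k\le m\le M\text{ and }\deg w\le2m .
\end{equation}

The next lemma compares the true and fitted models by passing the data through both prewhitening filters. No filter is ever inverted.

\begin{lemma}\label{L:cross}
Suppose that $\cE$ occurs and that $(P,\Gamma)\in\cC_{k'}$ with $k'\le k$. Put
\[
U=A_P\,bb^*,\qquad V=|a|^2B_\Gamma .
\]
Let $m\in[k,M]$ be a power of two and let $\deg v\le m-k$. Then
\[
|\av{v(V-U)v^*}|\le3\eps_m\av{vUv^*}\qquad\text{and}\qquad|\av{v(V-U)v^*}|\le\av{vVv^*}.
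\]
\end{lemma}

\begin{proof}
We evaluate $q=Q_P(av)$ in two ways. Since $\deg(av)\le m$, the constraint~\eqref{e:constraint} gives
\[
|q-\av{vVv^*}|\le\eps_m\av{vVv^*}.
\]
Scalar filters commute with all others. Also, $\deg(c_iv)\le M$, so for $t>2M$ the filter $c_iv$ involves only times at which~\eqref{e:model} holds. Therefore $q=\sum_i\|c_ivb\|_\xi^2$. We have $\deg(c_ivb)\le2m$ and $\sum_i\|c_ivb\|^2=\av{vUv^*}$, so~\eqref{e:event} gives
\[
|q-\av{vUv^*}|\le\tfrac14\eps_m\av{vUv^*}.
\]
Because $\eps_m\le1/2$, these two bounds imply $\av{vVv^*}\le\frac94\av{vUv^*}$ and $0\le\av{vUv^*}\le2\av{vVv^*}$. The first conclusion now follows from the triangle inequality, and the second is immediate.
\end{proof}

The difference $V-U$ is a trigonometric polynomial of low degree. Its value at a point can therefore be recovered from its Toeplitz form without smoothing bias.

\begin{lemma}\label{L:point}
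Let $1\le d\le l$ be integers. Let $H$ be an $r\times r$ matrix polynomial and $R$ a Hermitian matrix trigonometric polynomial, both of degree at most $d$. Suppose that
\begin{equation}\label{e:form}
|\av{vRv^*}|\le\eps\|vH\|^2\qquad\text{whenever }\deg v\le5l .
\end{equation}
Then, for every $\omega$ and every $w$ of degree at most $l$,
\[
|w(\omega)R(\omega)w(\omega)^*|\le4l\eps\,\|wH\|^2 .
\]
\end{lemma}

\begin{proof}
Since the form in~\eqref{e:form} is Hermitian, we have $|\av{v_1Rv_2^*}|\le\eps\|v_1H\|\,\|v_2H\|$ for all $v_1,v_2$ of degree at most $5l$. Let
\[
\mathcal D(\lambda)=\sum_{|j|\le2l}e^{\ri j(\lambda-\omega)} .
\]
The function $wRw^*$ has degree at most $l+d\le2l$, so its value at $\omega$ is exactly $\av{\mathcal D\,wRw^*}$. This equals $\av{v_1Rv_2^*}$ for $v_1=z^{2l}\mathcal Dw$ and $v_2=z^{2l}w$, which are polynomials of degree at most $5l$.

Clearly $\|v_2H\|=\|wH\|$. As $wH$ has at most $2l+1$ coefficients, the Cauchy--Schwarz inequality gives
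\[
\|v_1H\|^2\le\av{\mathcal D^2}\sup|wH|^2\le(4l+1)(2l+1)\|wH\|^2\le16l^2\|wH\|^2 .\qedhere
\]
\end{proof}

To use Lemma~\ref{L:point} we need a filter $w$ for which $wH$ is concentrated near $\omega$. This is a question about Christoffel functions, whose classical estimates are due to \cite{mate1980}. A dimension count gives a bound that is uniform in $H$.

\begin{lemma}\label{L:most}
In Lemma~\ref{L:point}, assume also that $\det H$ is not identically zero. Then, outside a set of frequencies of measure at most $2rd/l$,
\[
-8\eps\,HH^*\preceq R\preceq8\eps\,HH^* .
\]
\end{lemma}

\begin{proof}
The row polynomials of degree at most $l+d$ form a Hilbert space of dimension $r(l+d+1)$. Its subspace $\{wH:\deg w\le l\}$ has dimension $r(l+1)$. Let $(s_j)$ be an orthonormal basis of this subspace, and let $(y_j)_{j=1}^{rd}$ be one of its orthogonal complement. The sum of $y(\omega)^*y(\omega)$ over an orthonormal basis of the whole space does not depend on the basis. Evaluating it in the monomial basis gives
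\[
K(\omega):=\sum_js_j(\omega)^*s_j(\omega)=(l+d+1)I-\sum_{j=1}^{rd}y_j(\omega)^*y_j(\omega).
\]
The trace of the last sum has average $rd$. By Markov's inequality, $K(\omega)\succeq(l/2)I$ outside a set of measure at most $2rd/l$.

Fix such an $\omega$ at which $H(\omega)$ is invertible; this excludes only finitely many further points. For a row vector $x$, put
\[
s=\sum_j\{xK(\omega)^{-1}s_j(\omega)^*\}\,s_j .
\]
Then $s(\omega)=x$ and $\|s\|^2=xK(\omega)^{-1}x^*\le2|x|^2/l$. Moreover $s=wH$ for some $w$ of degree at most $l$, and $w(\omega)=xH(\omega)^{-1}$. Lemma~\ref{L:point} now gives, at the frequency $\omega$,
\[
|xH^{-1}R(H^{-1})^*x^*|\le8\eps|x|^2 .
\]
As $x$ is arbitrary, the result follows.
\end{proof}

We can now prove the theorems.

\begin{proof}[Proof of Theorem~\ref{T:main}, parts (a) and (b)]
Let $P_0=(a_ja_l)$ and $\Gamma_0=(b_jb_l^T)$. Then $\tr P_0=1$, $A_{P_0}=|a|^2$ and $B_{\Gamma_0}=bb^*$. For $\deg v\le m$, we have $Q_{P_0}(v)=\|vb\|_\xi^2$ and $\deg(vb)\le2m$. By~\eqref{e:event}, this pair satisfies~\eqref{e:constraint} even with $\eps_m/4$ in place of $\eps_m$. This proves (a).

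For (b), let $(P,\Gamma)\in\cC_{k'}$. By the Fej\'er--Riesz theorem, $A_P=|u|^2$ for a non-zero polynomial $u$ of degree at most $k$. Put $H=ub$, so that $U=HH^*$ and $\det H\not\equiv0$. Let $m\in[16k,M]$ be a power of two, and take $d=2k$ and $l=m/8$. Then $d\le l$ and $5l\le m-k$.

By Lemma~\ref{L:cross}, condition~\eqref{e:form} holds for $R=V-U$ with $\eps=3\eps_m$. Apply Lemma~\ref{L:most} and divide by $A_P|a|^2$. Outside a set of measure at most $32rk/m$, we obtain
\[
-24\eps_mf_0\preceq\hat f-f_0\preceq24\eps_mf_0 .
\]
By Assumption 2, $f$ lies between $(1\pm\eps_m/4)f_0$. Since $\eps_m\le1/2$, it follows that
\begin{equation}\label{e:scale}
\meas\{\rho>28\eps_m\}\le32rk/m .
\end{equation}

Given $\gamma\in(0,1]$, let $m$ be the largest power of two with $28\eps_m\le\gamma$. If this $m$ exists and is at least $16k$, then $m\le M$ and $m\ge cn\gamma^2/\Lambda$, so~\eqref{e:scale} gives~\eqref{e:weak}. Otherwise $n\gamma^2\le Ck\Lambda$, and~\eqref{e:weak} holds because its right side exceeds one for a suitable constant. Finally,
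\[
\av{\min(1,\rho^2)}\le\frac1n+\int_{n^{-1/2}}^12\gamma\,\meas\{\rho>\gamma\}\,d\gamma ,
\]
which gives~\eqref{e:strong}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}, part (c)]
Rescale the data so that $\sum_t|X_t|^2=1$. We drop the condition $\tr P=1$, which can be restored at the end by homogeneity. The unknown symmetric pair then lies in a Euclidean space of dimension $p=\cO(r^2k^2)$. Call a pair \emph{interior} if both matrices are positive definite and~\eqref{e:constraint} holds with $\eps_m/2$ in place of $\eps_m$.

We first show that the interior pairs contain a ball. Perturbing $P$ and $\Gamma$ by at most $\theta$ in operator norm changes each of $Q_P(v)$ and $\av{vB_\Gamma v^*}$ by at most $(k+1)\theta\|v\|^2$. Here we used $\|z^jv\|_X^2\le(M+1)\|v\|^2/N\le\|v\|^2$ for $0\le j\le k$. Take
\[
\theta=\frac{\mu}{20(k+1)n^{1/2}} .
\]
Each change is then at most $(\eps_m/20)\av{v\,bb^*v^*}$. Since $(P_0,\Gamma_0)$ satisfies the constraints with $\eps_m/4$, the ball of radius $\theta/3$ about $(P_0+\theta I/2,\Gamma_0+\theta I/2)$ consists of interior pairs. Applying those constraints to constant $v$ gives $\mu\le\tr\Gamma_0\le2$. The ball therefore lies within distance 10 of the origin.

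The ellipsoid method \citep{grotschel1988} maintains an ellipsoid containing this ball. Given a half-space that contains the ball and does not have the current centre in its interior, it reduces the volume by a factor $e^{-1/\{2(p+1)\}}$ in $\cO(p^2)$ operations. It can therefore be given at most $\cO\{p^2(\chi+\log n)\}$ such half-spaces. It remains to describe a test that either supplies one or accepts the centre $(P,\Gamma)$.

If $P$ or $\Gamma$ is not positive definite, an attempted Cholesky factorization supplies a half-space. Otherwise, consider each $m$ in turn. Both forms in~\eqref{e:constraint} have real symmetric matrices, of size $r(m+1)\le n$. The matrix of $\av{vB_\Gamma v^*}$ is positive definite with bandwidth $\cO(rk)$, so its Cholesky factorization $GG^T$ takes $\cO(nr^2k^2)$ operations. The matrix $\mathcal Q$ of $Q_P$ can be applied to a vector in $\cO(rkn\log n)$ operations by fast Fourier transforms, once the series $c_i(L)X$ have been formed. The constraint~\eqref{e:constraint} states that
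\[
\|\Xi\|\le\eps_m,\qquad\text{where }\Xi=G^{-1}\mathcal Q(G^{-1})^T-I .
\]

Draw a standard Gaussian vector $y_0$ and put $y=\Xi^sy_0$. The ratios $|\Xi^{i+1}y_0|/|\Xi^iy_0|$ are non-decreasing in $i$. Hence $|\Xi y|\ge\frac34\|\Xi\|\,|y|$, unless the projection of $y_0/|y_0|$ on a leading eigenvector is smaller than $(3/4)^s$. That event has probability at most $Cn^{1/2}(3/4)^s$. We take $s=\lceil C\log(nj)\rceil$ at the $j$th use of this step, so that the total failure probability is at most $n^{-2}$.

If $|\Xi y|>\frac12\eps_m|y|$, then the compression of $\Xi$ to the span of $y$ and $\Xi y$ has an eigenvalue of modulus greater than $\eps_m/2$. Its eigenvector gives a filter $v$ that violates~\eqref{e:constraint} with tolerance $\eps_m/2$. The violated inequality is linear in $(P,\Gamma)$ and holds for all interior pairs, so it is the required half-space. Its coefficients take $\cO(nr^2k^2+rn\log n)$ operations to compute. If instead $|\Xi y|\le\frac12\eps_m|y|$ for every $m$, then $\|\Xi\|\le\eps_m$ for every $m$, and we accept. Multiplying the cost of a test by the number of tests gives the stated bound.
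\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
We hide narrow peaks at unknown frequencies and apply Fano's inequality. Put
\[
s=\lfloor k/2\rfloor,\qquad u=\frac{n\gamma^2}{s},\qquad\delta=\frac{\log u}{2000\,n\gamma^2},\qquad q=\Bigl\lfloor\frac1{10s\delta}\Bigr\rfloor .
\]
By assumption $u$ is large, so $q\ge4u^{1/2}$. Divide the points $10\delta i$, for $1\le i\le sq$, into $s$ groups of size $q$. For each choice $(\omega_1,\ldots,\omega_s)$ of one point per group, define
\[
f(\omega)=1+12\gamma\sum_{j=1}^s\{\phi(\omega-\omega_j)+\phi(\omega+\omega_j)\},\qquad\phi(x)=\frac{\delta^2}{\delta^2+2-2\cos x}.
\]
This is a ratio of positive, even trigonometric polynomials of degree at most $2s\le k$. It is therefore the spectrum of a stationary, invertible ARMA model of order $k$.

We have $\phi\le1$, $\av{\phi}\le\delta/2$, $\phi(x)\ge1/2$ for $|x|\le\delta$, and $\phi(x)\le\pi^2\delta^2/(4x^2)$ for $|x|\le\pi$. The possible centres are at least $10\delta$ apart on the circle. Summing the tail bound shows that the sum defining $f$ is at most 2, so $1\le f\le2$. It also shows that within $\delta$ of any possible centre, the other centres contribute at most $1/8$ to that sum.

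Suppose that a point is chosen for $f_1$ but not for $f_2$. Within $\delta$ of that point,
\[
f_1-f_2\ge12\gamma\,(1/2-1/8)>4\gamma\ge\gamma(f_1+f_2).
\]
At these frequencies no estimate has relative error at most $\gamma$ for both spectra.

Each choice differs in fewer than $s/2$ groups from at most $2^sq^{s/2}$ choices. A greedy selection therefore gives a family of at least $(q/4)^{s/2}\ge u^{s/4}$ choices, any two of which differ in at least $s/2$ groups. For two members, the frequencies just described have measure at least $s\delta/(2\pi)$. Hence an estimate can satisfy $\meas\{\rho>\gamma\}<s\delta/(4\p i)$ for at most one member of the family, where $\p i$ denotes the circle constant $\pi$.

The covariance matrix $\Sigma$ of $n$ observations satisfies $\Sigma\succeq I$. Its Kullback--Leibler divergence from white noise is thus at most
\[
\tfrac14\|\Sigma-I\|_F^2\le\tfrac n4\av{(f-1)^2}\le72\,n\gamma^2s\delta=0.036\,s\log u .
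\]
By Fano's inequality \citep[Chapter 2]{tsybakov2009}, any rule for identifying the member errs with average probability at least
\[
1-\frac{0.036\,s\log u+\log2}{(s/4)\log u},
\]
which exceeds $1/2$ for large $u$. Since $s\delta/(4\pi)\ge ck\log(n\gamma^2/k)/(n\gamma^2)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:forecast}]
We take $C_2$ large in terms of $C_0$ and the constant in~\eqref{e:weak}. Then $16k\le M$ and $k\delta\le1/2$. Also, the set $\mathcal B=\{\rho>1/2\}$ satisfies $\meas\mathcal B\le Ck\log n/n\le1/2$. In particular $B_\Gamma$ is not identically zero.

For (a), the Fej\'er--Riesz theorem gives
\[
\psi:=\log(\hat f/f)=\psi_0+\sum_{j\le4k}\pm\log|1-\zeta_jz|^2,
\]
where $\psi_0$ is a constant and $|\zeta_j|\le1$. For $0\le x\le1$ and $|z|=1$ we have $|1-z|/2\le|1-xz|\le2$. Each summand therefore has $L^p$ norm at most $Cp$, for every $p\ge1$. As $|\psi|\le\log2$ on a set of measure at least $1/2$, it follows that $|\psi_0|\le Ck$. Thus $\psi$ has $L^p$ norm at most $Ckp$. H\"older's inequality with $p=\log n$ gives
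\[
\av{\psi^21_{\mathcal B}}\le\av{|\psi|^{2p}}^{1/p}(Ck\log n/n)^{1-1/p}\le Ck^3\log^3n/n .
\]
Outside $\mathcal B$ we have $\psi^2\le4\min(1,\rho^2)$, so~\eqref{e:strong} completes the proof of (a).

For (b), we first show that $f/\tilde f$ is bounded at \emph{every} frequency. Write $\tilde f=\tilde B/A_P$ and $\tilde V=|a|^2\tilde B$. For $|y|\le1$ we have
\[
|1-(1-\delta)y|^2-(1-\delta)|1-y|^2=\delta\{1-(1-\delta)|y|^2\}\ge0 .
\]
Hence $V\le(1-\delta)^{-k}\tilde V\le2\tilde V$. By the assumption on $a$, we can write $\tilde V=|H|^2$ with
\[
H=H_0\prod_{j=1}^{2k}(1-\zeta_jz),\qquad|\zeta_j|\le1-\delta .
\]
The second bound of Lemma~\ref{L:cross}, at $m=M$, gives~\eqref{e:form} with $R=V-U$, $d=2k$, $l=M/8$ and $\eps=2$.

Fix $\omega$, let $q=\lceil\delta^{-1}\log(4k)\rceil$, and define
\[
w=w_0\prod_{j=1}^{2k}\sum_{i=0}^{q-1}(\zeta_jz)^i,\qquad w_0=\sum_{i=0}^{l/2}(e^{\ri\omega}z)^i .
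\]
For large $C_2$ we have $2kq\le4n/(C_2\log n)\le l/2$, so $\deg w\le l$. Moreover $wH=H_0w_0\prod_j\{1-(\zeta_jz)^q\}$, and the last product has modulus between $1/2$ and $2$ because $|\zeta_j|^q\le1/(4k)$. Therefore
\[
|w(\omega)H(\omega)|^2\ge\tfrac14|H_0|^2(l/2+1)^2,\qquad\|wH\|^2\le4|H_0|^2(l/2+1).
\]
Lemma~\ref{L:point} now yields $|V-U|\le256\tilde V$ at $\omega$. Consequently $x:=f/\tilde f=U/\tilde V\le258$ everywhere.

It follows that $x-1-\log x\le C\log^2x$. By Parseval's identity, the change in $\log|1-\beta_jz|^2$ caused by shrinking one root has squared $L^2$ norm at most
\[
2\sum_{i\ge1}\frac{\{1-(1-\delta)^i\}^2}{i^2}\le C\delta .
\]
Thus $\av{\log^2(\tilde f/\hat f)}\le Ck^2\delta$. Combining this with (a) gives the bound on $D=D(f,\tilde f)$.

Finally, write $\tilde f=\tilde\sigma^2/|\varphi|^2$, where $\varphi$ is the prediction-error filter of the fitted model. Then $\varphi(0)=1$ and $\av{\log|\varphi|^2}=0$. On an independent copy of $X$, its mean squared error is $\av{|\varphi|^2f}=\tilde\sigma^2\av{x}$. By Kolmogorov's formula, the optimal error is $\exp\av{\log f}=\tilde\sigma^2e^{y}$, where $y=\av{\log x}$. The ratio of the two is $(1+y+D)e^{-y}\le e^D$, as required.
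\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Andrews and Cheng(2012)]{andrews2012} Andrews, D. W. K. and Cheng, X. (2012). Estimation and inference with weak, semi-strong, and strong identification. \emph{Econometrica} 80, 2153--2211.
\bibitem[Bakshi et al.(2023)]{bakshi2023} Bakshi, A., Liu, A., Moitra, A. and Yau, M. (2023). A new approach to learning linear dynamical systems. \emph{ACM Symposium on Theory of Computing}.
\bibitem[Bonito and Pasciak(2015)]{bonito2015} Bonito, A. and Pasciak, J. E. (2015). Numerical approximation of fractional powers of elliptic operators. \emph{Math. Comp.} 84, 2083--2110.
\bibitem[Dahlhaus(1988)]{dahlhaus1988} Dahlhaus, R. (1988). Small sample effects in time series analysis: a new asymptotic theory and a new estimate. \emph{Ann. Statist.} 16, 808--841.
\bibitem[Davies and Kovac(2004)]{davies2004} Davies, P. L. and Kovac, A. (2004). Densities, spectral densities and modality. \emph{Ann. Statist.} 32, 1093--1136.
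\bibitem[Davis and Dunsmuir(1996)]{davis1996} Davis, R. A. and Dunsmuir, W. T. M. (1996). Maximum likelihood estimation for MA(1) processes with a root on or near the unit circle. \emph{Econometric Theory} 12, 1--29.
\bibitem[Gr\"otschel et al.(1988)]{grotschel1988} Gr\"otschel, M., Lov\'asz, L. and Schrijver, A. (1988). \emph{Geometric Algorithms and Combinatorial Optimization}. Springer.
\bibitem[Hannan(1973)]{hannan1973} Hannan, E. J. (1973). The asymptotic theory of linear time-series models. \emph{J. Appl. Probab.} 10, 130--145.
\bibitem[Hannan and Rissanen(1982)]{hannan1982} Hannan, E. J. and Rissanen, J. (1982). Recursive estimation of mixed autoregressive-moving average order. \emph{Biometrika} 69, 81--94.
\bibitem[Harchaoui et al.(2015)]{harchaoui2015} Harchaoui, Z., Juditsky, A., Nemirovski, A. and Ostrovsky, D. (2015). Adaptive recovery of signals by convex optimization. \emph{Conference on Learning Theory}.
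\bibitem[Lee(2022)]{lee2022} Lee, H. (2022). Improved rates for prediction and identification of partially observed linear dynamical systems. \emph{Algorithmic Learning Theory}.
\bibitem[M\'at\'e and Nevai(1980)]{mate1980} M\'at\'e, A. and Nevai, P. (1980). Bernstein's inequality in $L^p$ for $0<p<1$ and $(C,1)$ bounds for orthogonal polynomials. \emph{Ann. of Math.} 111, 145--154.
\bibitem[Oymak and Ozay(2019)]{oymak2019} Oymak, S. and Ozay, N. (2019). Non-asymptotic identification of LTI systems from a single trajectory. \emph{American Control Conference}.
\bibitem[Rashidinejad et al.(2020)]{rashidinejad2020} Rashidinejad, P., Jiao, J. and Russell, S. (2020). SLIP: learning to predict in unknown dynamical systems with long-term memory. \emph{Advances in Neural Information Processing Systems} 33.
\bibitem[Rudelson and Vershynin(2013)]{rudelson2013} Rudelson, M. and Vershynin, R. (2013). Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.} 18, no. 82.
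\bibitem[Simchowitz et al.(2019)]{simchowitz2019} Simchowitz, M., Boczar, R. and Recht, B. (2019). Learning linear dynamical systems with semi-parametric least squares. \emph{Conference on Learning Theory}.
\bibitem[Stoica et al.(2000)]{stoica2000} Stoica, P., McKelvey, T. and Mari, J. (2000). MA estimation in polynomial time. \emph{IEEE Trans. Signal Process.} 48, 1999--2012.
\bibitem[Sykulski et al.(2016)]{sykulski2016} Sykulski, A. M., Olhede, S. C., Lilly, J. M., Guillaumin, A. P. and Early, J. J. (2016). The de-biased Whittle likelihood. arXiv:1605.06718.
\bibitem[Tsiamis and Pappas(2019)]{tsiamis2019} Tsiamis, A. and Pappas, G. J. (2019). Finite sample analysis of stochastic system identification. \emph{IEEE Conference on Decision and Control}.
\bibitem[Tsiamis and Pappas(2023)]{tsiamis2023} Tsiamis, A. and Pappas, G. J. (2023). Online learning of the Kalman filter with logarithmic regret. \emph{IEEE Trans. Automat. Control} 68, 2774--2789.
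\bibitem[Tsybakov(2009)]{tsybakov2009} Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.
\bibitem[Velasco and Robinson(2000)]{velasco2000} Velasco, C. and Robinson, P. M. (2000). Whittle pseudo-maximum likelihood estimation for nonstationary time series. \emph{J. Amer. Statist. Assoc.} 95, 1229--1243.
\bibitem[Whittle(1953)]{whittle1953} Whittle, P. (1953). Estimation and information in stationary time series. \emph{Ark. Mat.} 2, 423--434.
\end{thebibliography}
\end{document}
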